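# The Lebesgue component of semiclassical measures for quantum cat maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\in \mathrm{Sp}(2g,\mathbb Z)$, and suppose that every positive power of $A$ has irreducible characteristic polynomial. The semiclassical measures of the quantized map are known to have full support. We prove that for $g\ge2$ every such measure satisfies $\mu\ge\frac12\mathrm{Leb}$, with no restriction on the eigenfunctions or on the Planck constants. This also proves the Anantharaman–Koch–Nonnenmacher entropy conjecture for these maps. For $g=1$ we construct semiclassical measures that are singular with respect to Lebesgue measure. Finally, in every dimension, we prove that all eigenfunctions equidistribute when the inverse Planck constant $N$ has a prime factor modulo which the ratios of the eigenvalues of $A$ have order above $\exp((\log N)^\varepsilon)$.

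## 1. Introduction

### 1.1. Setting

Let $\omega$ be the standard symplectic form on $\mathbb R^{2g}$, let $e(x)=e^{2\pi ix}$, and let $A\in\mathrm{Sp}(2g,\mathbb Z)$. A *quantization of $A$ at level $N$* consists of unitary operators $U$ and $T(m)$, $m\in\mathbb Z^{2g}$, on a finite-dimensional Hilbert space, such that
$$T(m)T(n)=e\Big(\frac{\omega(m,n)}{2N}\Big)T(m+n),\qquad UT(m)U^{-1}=T(Am).\tag{1}$$
This includes the Hannay–Berry quantization [HB] and its versions with Floquet parameters [BD, DJ].

For a smooth function $a(x)=\sum_m\hat a(m)e(\omega(m,x))$ on $\mathbb T^{2g}$, put $\mathrm{Op}(a)=\sum_m\hat a(m)T(m)$. Then
$$\mathrm{Op}(a)^*=\mathrm{Op}(\bar a),\quad \mathrm{Op}(a)\mathrm{Op}(b)=\mathrm{Op}(ab)+O(N^{-1}),\quad U^{-1}\mathrm{Op}(a)U=\mathrm{Op}(a\circ A).$$
Any sequence of unit vectors $\psi_j$ at levels $N_j\to\infty$ has a subsequence along which $\langle \mathrm{Op}(a)\psi_j,\psi_j\rangle\to\int a\,d\mu$ for all $a$, where $\mu$ is a probability measure. If the $\psi_j$ are eigenvectors of $U$, then $\mu$ is $A$-invariant and is called a *semiclassical measure*. The basic problem is how far $\mu$ can be from Lebesgue measure.

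Call $A$ *totally irreducible* if the characteristic polynomial of $A^k$ is irreducible over $\mathbb Q$ for every $k\geq1$. For $g=1$ this means that $A$ is hyperbolic. For every $g$ it holds for 100% of matrices, by the appendix of Anderson and Lemke Oliver to [Ki].

### 1.2. Previous results

*Support.* Using the fractal uncertainty principle, Schwartz [S] proved that $\mu$ has full support when $g=1$. Dyatlov and Jézéquel [DJ] extended this to irreducible $A$ with a simple dominant eigenvalue, and Kim [Ki] to all totally irreducible $A$. These results do not decide whether $\mu$ has a Lebesgue component.

*Entropy.* Let $\Lambda$ be the spectral radius of $A$. Rivière [Ri] proved that
$$h_{KS}(\mu)\ge\sum_\lambda\max\big(\log|\lambda|-\tfrac12\log\Lambda,\,0\big),$$
where $\lambda$ runs over the eigenvalues. The bound conjectured by Anantharaman, Koch and Nonnenmacher [AKN] is half the topological entropy. The two agree only when all positive Lyapunov exponents are equal.

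*Lebesgue component.* For $g=1$, Faure, Nonnenmacher and De Bièvre [FND] showed that $\frac12(\delta_0+\mathrm{Leb})$ is a semiclassical measure. Faure and Nonnenmacher [FN] showed that the Lebesgue part weighs at least as much as the atomic part; see also Brooks [Br].

Positive lower bounds valid at all levels have required extra symmetry. Joint eigenfunctions of the Hecke operators equidistribute [KR1, Ke]. Rivière and Wolf [RW] obtained a Lebesgue component of weight at least $\frac12$ for joint eigenfunctions of irreducible $\mathbb Z^r$-actions, $r\ge2$.

*Equidistribution at special levels.* For $g=1$, Kurlberg and Rudnick [KR2] proved that all eigenfunctions equidistribute if the order of $A$ modulo $N$ is somewhat larger than $N^{1/2}$ and $N$ is suitably generic. For prime $N$, Bourgain [Bo] lowered the threshold to $N^\varepsilon$. For $g\geq2$, equidistribution is known along a set of levels of density one [KORS], and along powers of suitable fixed primes [BS].

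### 1.3. New results

**Theorem 1.** *Let $g\ge2$ and let $A\in\mathrm{Sp}(2g,\mathbb Z)$ be totally irreducible. Then every semiclassical measure satisfies*
$$\mu\ge\tfrac12\,\mathrm{Leb}.$$

Thus $\mu(\Omega)\ge\frac12\mathrm{Leb}(\Omega)$ for every Borel set $\Omega$. Since entropy is affine, we also obtain the conjectured bound
$$h_{KS}(\mu)\ge\frac12\sum_{|\lambda|>1}\log|\lambda|.$$

Some irreducibility is necessary, by examples in [Ke, Ki]. The hypothesis $g\ge2$ is necessary too: in the setting of [S], no positive constant can replace $\frac12$.

**Theorem 2.** *Let $A=(a_{ij})\in \mathrm{SL}(2,\mathbb Z)$ be hyperbolic, with $a_{11}a_{12}\equiv a_{21}a_{22}\equiv0\pmod 2$. Its Hannay–Berry quantization has a semiclassical measure that is singular with respect to Lebesgue measure.*

For the last result, let $\Delta_n$ be the discriminant of the characteristic polynomial of $A^n$. For a prime $p$, let $\varpi(p)$ be the least $n\ge1$ with $p\mid\Delta_n$. This is the least order of a ratio $\lambda_i/\lambda_j$, $i\ne j$, of eigenvalues of $A$ modulo $p$. If $g=1$ and $p\nmid\Delta_1$, the order of $A$ modulo $p$ is $\varpi(p)$ or $2\varpi(p)$.

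**Theorem 3.** *Let $g\ge1$ and let $A$ be totally irreducible. For every $m\in\mathbb Z^{2g}\setminus\{0\}$ and $\beta>0$ there is a constant $C$ with the following property. If $N\geq3$ and $U$ has unit eigenvectors $\psi,\psi'$ with $|\langle T(m)\psi,\psi'\rangle|\ge\beta$, then every prime $p\mid N$ satisfies*
$$\varpi(p)\le\exp\exp\big(C\sqrt{\log\log N}\big).$$

The right side is $\exp((\log N)^{o(1)})$, whereas Bourgain's threshold is $\exp(\varepsilon\log N)$.

**Corollary 4.** *Let $A$ be totally irreducible, and let $\mathcal N$ be the set of $N\geq 3$ having a prime factor $p$ with $\varpi(p)>\exp\exp((\log\log N)^{2/3})$. Along $\mathcal N$, the only semiclassical measure is $\mathrm{Leb}$. For every $\varepsilon\in(0,1)$, the complement of $\mathcal N$ contains $O(\exp((\log x)^{\varepsilon}))$ primes up to $x$, and $O(x\exp(-(\log x)^{1-\varepsilon}))$ integers up to $x$.*

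We do not know whether $\mu=\mathrm{Leb}$ always holds in Theorem 1. Also, unlike [Bo], Theorem 3 gives no power-saving rate.

### 1.4. Method

Time correlations in an eigenstate are Fourier coefficients of measures on the circle. Exchanging the two observables multiplies a correlation by the phase $e(\omega(m,A^tn)/N)$. If equidistribution fails, the correlations are often large, so this phase must itself behave like a sequence of Fourier coefficients. Harmonic analysis and Diophantine arguments then show that this is rarely possible.

Comparing an eigenfunction with itself at time $\log N/\log\Lambda$ goes back to [FN]. That lasting noncommutativity restricts invariant states is familiar in $C^*$-dynamics [NT]. The arithmetic in §3.2 is Pisot's classical argument. Section 4 uses the short periods exploited in [FND]. Section 5 uses random sampling as in [CLS], and Konyagin's idea [Ko] of applying Dobrowolski's bound to a recurrence satisfied by small residues.

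## 2. Preliminaries

Let $B$ be the space of functions $f(t)=\int e(t\alpha)\,d\sigma(\alpha)$ on $\mathbb Z$, where $\sigma$ is a complex measure on $\mathbb R/\mathbb Z$. Let $\|f\|_B$ be the total variation of $\sigma$. We use these standard facts:

- $B$ is a Banach algebra under pointwise multiplication, and $\|f\|_\infty\le\|f\|_B\le\|f\|_{\ell^1}$.
- Complex conjugation and the substitutions $t\mapsto t_0+qt$ do not increase the norm.
- A bounded sequence in $B$ has a subsequence converging pointwise to an element of $B$.
- If $W$ is unitary, then $t\mapsto\langle W^t\phi,\phi'\rangle$ has norm at most $\|\phi\|\|\phi'\|$.

We need four published theorems. Here $\mathrm{ht}$ is the absolute logarithmic Weil height.

**(R)** (F. and M. Riesz.) If $f\in B$ vanishes for $t<0$, then its measure is absolutely continuous. In particular $f(t)\to0$ as $t\to\infty$.

**(H)** (McGehee–Pigno–Smith [MPS].) If $f\in B$ is supported in $\{n_1<n_2<\cdots\}$, then $\sum_i|f(n_i)|/i\le C\|f\|_B$, with $C$ absolute.

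**(L)** (Linear forms in logarithms [Ma].) Fix a number field in $\mathbb C$ and a nonzero element $\alpha$ of it. There is $C$ such that, for every nonzero $\gamma$ in the field and every integer $z\ge2$ with $\alpha^z\gamma\ne1$,
$$|\alpha^z\gamma-1|\ge\exp\big(-C(1+\mathrm{ht}\,\gamma)\log z\big).$$

**(D)** (A weak form of Dobrowolski's theorem [Do].) A nonzero algebraic number of degree at most $R$ that is not a root of unity has height at least $cR^{-2}$, with $c>0$ absolute.

From now on $A$ is totally irreducible. Then $K=\mathbb Q[A]$ is a field of degree $2g$, and $\mathbb Q[A^s]=K$ for all $s\ge1$. The eigenvalues are simple. No eigenvalue, and no ratio of distinct eigenvalues, is a root of unity. Hence all positive powers of $A$ are ergodic, and $\Lambda>1$ by Kronecker's theorem.

For nonzero $m,n\in\mathbb Z^{2g}$ we have $Kn=\mathbb Q^{2g}$. Therefore
$$(X,Y)\mapsto\omega(m,XYn)\quad\text{is a nondegenerate bilinear form on }K.\tag{2}$$

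Given a unit eigenvector $\psi$ with $U\psi=z\psi$, put $W=z^{-1}U$ and
$$c_{m,n}(t)=\langle T(m)T(A^tn)\psi,\psi\rangle,\qquad w_{m,n}=|c_{m,n}|^2,\qquad\theta_{m,n}(t)=\frac{\omega(m,A^tn)}N.$$

**Lemma 5.** *For integers $r$ and $E\geq\max(1,|r|)$, we have $\|w_{m,n}^E\,e(r\theta_{m,n})\|_B\le1$.*

*Proof.* By (1), $T(A^tn)\psi=W^tT(n)\psi$. So both
$$c(t)=\langle W^tT(n)\psi,T(-m)\psi\rangle\quad\text{and}\quad c'(t):=\langle T(A^tn)T(m)\psi,\psi\rangle=\langle T(m)\psi,W^tT(-n)\psi\rangle$$
have norm at most $1$ in $B$. Also $c=e(\theta)c'$ by (1). Hence $w=c\bar c$, $we(\theta)=c\,\overline{c'}$ and $we(-\theta)=\bar c\,c'$ have norm at most $1$. Take products. ∎

## 3. Proof of Theorem 1

For a real matrix $X$, let $|X|$ be the largest modulus of an entry, and let $d(X)$ be the largest distance from an entry to $\mathbb Z$.

### 3.1. Reduction to a statement about $A^t/N$

**Proposition 6.** *Let $g\geq1$. Suppose that eigenvectors $\psi_j$ at levels $N_j$ converge to $\mu$, and that $\mu\ge\frac12\mathrm{Leb}$ fails. Then there are an integer $D\ge1$, a constant $C$ and, for all large $j$, functions $F_j\in B$ with*
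$$\|F_j\|_B\le C,\qquad C^{-1}d(DA^t/N_j)^2\le F_j(t)\le C\,d(DA^t/N_j)^2\quad\text{for all }t\in\mathbb Z.$$

*Proof.* **Step 1: at every time, some correlation is large.** The absolutely continuous part of $\mu$ is invariant, so by ergodicity it is a multiple of $\mathrm{Leb}$. Hence there is a Lebesgue null set $Z$ with $\mu(Z)>\frac12$, that is, $2\mu(Z)^2>\mu(Z)$.

Approximate $1_Z$ in $L^2(\mu+\mathrm{Leb})$ by a real trigonometric polynomial, and subtract its constant term, which is small. This gives a real trigonometric polynomial $a$, with frequencies in a finite set $\mathcal F\subset\mathbb Z^{2g}\setminus\{0\}$, such that
$$2\Big(\int a\,d\mu\Big)^2-\int a^2\,d\mu>0.\tag{3}$$

Write $\psi=\psi_j$ and $\phi=\mathrm{Op}(a)\psi$. The unitary $W$ fixes $\psi$. Splitting $\phi$ along $\psi$ and its orthogonal complement gives
$$\operatorname{Re}\langle W^t\phi,\phi\rangle\ge2|\langle\phi,\psi\rangle|^2-\|\phi\|^2\qquad(t\in\mathbb Z).$$
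The right side tends to the left side of (3). Moreover,
$$\langle W^t\phi,\phi\rangle=\sum_{m,n\in\mathcal F}\hat a(m)\hat a(n)c_{m,n}(t).$$
So there is $\kappa>0$ such that, for large $j$ and every $t$, some pair $(m,n)\in\mathcal F^2$ has $w_{m,n}(t)\ge\kappa$. Colour $t$ by one such pair.

**Step 2: recovering the entries of $A^t/N$.** By van der Waerden's theorem there is $L$ such that every colouring of $\{0,\dots,L\}$ by $\mathcal F^2$ has a monochromatic progression of length $2g$.

Call $\pi=(m,n,b,s)$ a *pattern* if $m,n\in\mathcal F$, $s\geq1$ and $0\le b\le b+(2g-1)s\le L$. There are finitely many patterns. For each one, the matrices $A^{b+is}$, $0\le i<2g$, form a basis of $K$. By (2), the linear forms $X\mapsto\omega(m,A^{b+is}Xn)$ form a basis of the dual of $K$.

Express the matrix entries $X\mapsto X_{kl}$ in these bases and clear all denominators at once. We obtain $D\ge1$ and integers $r_i=r_i(\pi,k,l)$ such that, for every pattern and all $t,k,l$,
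$$\frac{D(A^t)_{kl}}N=\sum_{i=0}^{2g-1}r_i\,\theta_{m,n}(t+b+is).$$
Let $E\geq1$ bound all the $|r_i|$, and put
$$G_\pi(t)=\prod_{i=0}^{2g-1}w_{m,n}(t+b+is)^E.$$
By Lemma 5, both $G_\pi(t)$ and $G_\pi(t)e(D(A^t)_{kl}/N)$ have norm at most $1$ in $B$. By the choice of $L$, we have $\sum_\pi G_\pi(t)\ge\kappa^{2gE}$ for every $t$. Therefore
$$F_j(t)=\sum_\pi G_\pi(t)\sum_{k,l}\Big(1-\operatorname{Re}e\big(D(A^t)_{kl}/N_j\big)\Big)$$
has the required properties. ∎

Suppose now that Theorem 1 fails. Take $D$ and $F_j$ from Proposition 6, and put $\tau_j=\lfloor\log N_j/\log\Lambda\rfloor$. The spectrum of $A$ is symmetric under inversion, so the next two cases cover all possibilities.

### 3.2. First case: some eigenvalue satisfies $1\le|\lambda'|<\Lambda$

Pass to a subsequence along which $DA^{\tau_j}/N_j\to Y$ and $F_j(\tau_j+\cdot)\to F\in B$ pointwise. Then $F(t)\asymp d(A^tY)^2$.

The matrix $Y$ acts on the $\lambda$-eigenline of $A$ by a scalar $y(\lambda)$. This scalar is zero if $|\lambda|<\Lambda$ and nonzero if $|\lambda|=\Lambda$. In particular $|A^tY|\ll\Lambda^t$ for all $t\in\mathbb Z$.

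It follows that $F\cdot1_{t<0}$ lies in $\ell^1$, and hence in $B$. Applying (R) to $F\cdot 1_{t\ge0}$ gives
$$d(A^tY)\to0\qquad(t\to+\infty).$$

Write $A^tY=Z_t+o(1)$ with $Z_t$ integral. The integer matrices $Z_{t+1}-AZ_t$ and $Z_{t+1}-Z_tA$ tend to zero, so they vanish for large $t$. Thus $Z_t=A^tZ$ for large $t$, where $Z$ is integral and commutes with $A$. Since the characteristic polynomial is irreducible, $Z=P(A)$ for some $P\in\mathbb Q[x]$.

Now $A^t(Y-Z)\to0$, so
$$y(\lambda)=P(\lambda)\qquad\text{whenever }|\lambda|\ge1.\tag{4}$$
In particular $P(\lambda')=0$. By irreducibility, $P$ vanishes at every eigenvalue. This contradicts (4) at an eigenvalue of modulus $\Lambda$.

*Remark.* The derivation of (4) is also valid for $g=1$. It shows that in dimension two, $\mu\ge\frac12\mathrm{Leb}$ holds unless every limit point of $\lambda^{\tau_j}/N_j$ lies in $\mathbb Q(\lambda)$, where $\lambda$ is the expanding eigenvalue.

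### 3.3. Second case: every eigenvalue has modulus $\Lambda^{\pm1}$

We drop the index $j$, which is large. All constants are independent of it. Write
$$DA^t/N=Z_t+Y_t,$$
where $Z_t$ is integral and the entries of $Y_t$ lie in $[-\frac12,\frac12)$. Then $F(t)\asymp|Y_t|^2$. The matrices
$$J_t=AY_{t-1}-Y_t=Z_t-AZ_{t-1}$$
are integral, uniformly bounded, and periodic in $t$. Call $t$ a *carry* if $J_t\ne0$.

Let $z_1<z_2<\cdots$ be the positive carries, and set $z_0=0$. Since $|DA^t/N|\asymp\Lambda^{t-\tau}$ for $t\ge0$, we have $z_1=\tau+O(1)$.

**Claim.** *The number $M$ of carries in $[1,2\tau]$ is bounded.*

*Proof.* Suppose there is no carry within distance $s$ of $t$. Then $A^{\pm s}Y_t=Y_{t\pm s}$ is bounded. Splitting the columns of $Y_t$ into expanding and contracting parts gives $|Y_t|\ll\Lambda^{-s}$. At a carry $t$, on the other hand, $|Y_{t-1}|+|Y_t|\gg1$. So $G(t)=F(t-1)+F(t)$ satisfies
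$$G(z_k)\gg1\quad(k\ge1),\qquad G(t)\ll\sum_{k\ge0}\Lambda^{-2|t-z_k|}\quad(t\ge0).\tag{5}$$

Let $\chi(t)=\max(0,1-|t-2\tau|/(2\tau))$. This is a translate of the Fourier transform of a Fejér kernel, so $\|\chi\|_B=1$. Also $\chi(z_k)\ge\frac13$ for $1\le k\le M$. Put
$$\mathcal E=[0,4\tau]\cap\bigcup_{k\ge1}\{t\in\mathbb Z:\ |t-z_k|\le\log_\Lambda(k+1)\}.$$
By (5),
$$\sum_{t\notin\mathcal E}\chi(t)G(t)\ll\sum_{k\ge0}(k+1)^{-2}\ll1.$$
Hence $\|\chi G1_{\mathcal E}\|_B\ll1$.

If the $l$-th interval in the definition of $\mathcal E$ meets $[0,z_k]$, then $l-k\le\log_\Lambda(l+1)$, and so $l\ll k$. Thus $\mathcal E$ has $O(k\log(k+1))$ elements up to $z_k$. Applying (H) to $\chi G1_{\mathcal E}$ gives
$$\sum_{k=1}^M\frac1{k\log(k+1)}\ll1.$$
The full series diverges, so $M$ is bounded. ∎

Since $g\ge2$, there are distinct eigenvalues $\lambda_1,\lambda_2$ of modulus $\Lambda$. Choose row vectors $\ell_i$ and column vectors $v_i$ with algebraic entries, such that $\ell_iA=\lambda_i\ell_i$ and $\ell_iv_i=1$. We have $Y_0=(D/N)I$. Iterating $Y_{t-1}=A^{-1}(J_t+Y_t)$ gives, for every $n\ge1$,
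$$\frac DN=\sum_{t=1}^n\lambda_i^{-t}\,\ell_iJ_tv_i+O(\Lambda^{-n}),\qquad i=1,2.\tag{6}$$

Pass to a subsequence on which $M$ is constant. Let $r\in\{1,\dots,M\}$ be maximal such that $z_r-z_1\le(\log\tau)^{C'}$ for some constant $C'>0$ along some further subsequence. Pass to that subsequence. Then $\Delta=z_{r+1}-z_1$ eventually exceeds every fixed power of $\log\tau$. For $r<M$ this follows from maximality, and for $r=M$ it follows from $z_{M+1}>2\tau$.

Take $n=z_{r+1}-1$ in (6). This gives
$$\frac{D\lambda_i^{z_1}}N=\gamma_i+O(\Lambda^{-\Delta}),\qquad\gamma_i=\sum_{k=1}^r\lambda_i^{z_1-z_k}\,\ell_iJ_{z_k}v_i.$$
The left side has modulus $\asymp1$. With $\alpha=\lambda_1/\lambda_2$ and $\gamma=\gamma_2/\gamma_1$, we obtain
$$|\alpha^{z_1}\gamma-1|\ll\Lambda^{-\Delta}.$$

The numbers $\gamma$ lie in a fixed number field. Since $r$ is fixed and the $J_t$ lie in a finite set, $\mathrm{ht}\,\gamma\ll(\log\tau)^{C'}$. Since $\alpha$ is not a root of unity, $\mathrm{ht}(\alpha^{z_1})\gg\tau$. Hence $\alpha^{z_1}\gamma\ne1$.

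Now (L) gives $\Delta\ll(\log\tau)^{C'+1}$, a contradiction. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We construct a cyclic chain of almost commuting observables and take a top eigenvector of their sum. Maximality forces the Birkhoff averages of a certain function to differ, almost everywhere, from their Lebesgue value.

### 4.1. The chain

In the Hannay–Berry quantization, $T(m)$ depends only on $m$ modulo $2N$. Let $\lambda$ be the expanding eigenvalue, and put $p_t=(\lambda^t-\lambda^{-t})/(\lambda-\lambda^{-1})\in\mathbb Z$. Then
$$A^t=p_tA-p_{t-1}I,\qquad A^t-A^{-t}=p_t(A-A^{-1}).$$

Take $m=(2,0)$ and $\kappa=\omega(m,Am)\ne0$. Fix $s\geq 1$ so that
$$\gamma:=2\pi|\kappa|\Lambda^{-s}\in(0,\pi).$$
In this section, constants $C$ depend only on $A$ and $s$. Let $r$ be a large fixed integer, to be chosen below. Let $k\to\infty$ through odd integers, and put
$$n=rk,\qquad N=|p_n|.$$

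Then $A^{2n}\equiv I\pmod N$, so $A^{2n}m\equiv m\pmod{2N}$. The phase $\theta(t)=\omega(m,A^tm)/N=\kappa p_t/N$ is $2n$-periodic modulo $1$, and $|\theta(t)|\le C\Lambda^{|t|-n}$. Therefore
$$\big\|[T(A^tm),T(A^{t'}m)]\big\|\le C\Lambda^{-\operatorname{dist}(t-t',\;n+2n\mathbb Z)}.\tag{7}$$

Define
$$u_j=T(A^{2rj}m)\quad(j\in\mathbb Z/k\mathbb Z),\qquad H=\sum_j\operatorname{Re}u_j,\qquad v=T(\pm A^{n-s}m).$$
Choose the sign so that $v^{-1}u_0v=e^{-i\gamma_N}u_0$, where $\gamma_N=2\pi|\theta(n-s)|$. Note that $\gamma_N\to\gamma$.

For $0\le j<k$ we have $\operatorname{dist}(2rj,n+2n\mathbb Z)=r|2j-k|$, an odd multiple of $r$. Also $\operatorname{dist}(s+2rj,2n\mathbb Z)\ge2r\operatorname{dist}(j,k\mathbb Z)-s$. Writing $\epsilon(j)=\|[u_0,u_j]\|$, we deduce from (7) that
$$\sum_j\epsilon(j)+\sum_{j\ne0}\|[v,u_j]\|\le C\Lambda^{-r}.\tag{8}$$

Conjugation by $U^{2r}$ sends $u_j$ to $u_{j+1}$, so $U^{2r}$ commutes with $H$. Let $E$ be the largest eigenvalue of $H$. Choose a unit eigenvector $\psi^0$ of $U^{2r}$ with $H\psi^0=E\psi^0$. Along a subsequence, these vectors converge to an $A^{2r}$-invariant probability measure $\nu$.

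### 4.2. An operator inequality

Put $X_\pm=\frac12v^{\pm1}(1\mp iu_0)$. Write $u_0=e^{ix}$ in the functional calculus. Then $X_\pm^*X_\pm=\frac12(1\pm\sin x)$, so $\sum_\pm X_\pm^*X_\pm=1$. Moreover,
$$\sum_\pm X_\pm^*(\operatorname{Re}u_0)X_\pm=\sum_\pm\frac{1\pm\sin x}2\cos(x\mp\gamma_N)=\cos\gamma_N\cos x+\sin\gamma_N\sin^2x.$$
For $j\ne0$,
$$\Big\|\sum_\pm X_\pm^*u_jX_\pm-u_j\Big\|\le2\|[v,u_j]\|+\epsilon(j).$$

Define a real function on the unit circle by
$$a(u)=\sin\gamma\,(\operatorname{Im}u)^2-(1-\cos\gamma)\operatorname{Re}u.$$
By (8), for large $N$,
$$E\ge\sum_\pm X_\pm^*HX_\pm\ge H+a(u_0)-\delta,\qquad\delta=C\Lambda^{-r}.$$
Fix $r$ so large that $\delta<\frac12\sin\gamma$.

Conjugate this inequality by powers of $U^{2r}$ and average. For $1\le L\le k$ we obtain
$$E-H\ge G-\delta,\qquad G=\frac1L\sum_{j=0}^{L-1}a(u_j)=\mathrm{Op}(a_L),\tag{9}$$
where
$$a_L(x)=\frac1L\sum_{j=0}^{L-1}a\big(e(\omega(m,A^{-2rj}x))\big),\qquad x\in\mathbb T^2.$$

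### 4.3. The measure $\nu$ is singular

The $u_j$ commute up to scalars. Hence, for $|l|,|l'|\le2$,
$$\big\|[u_i^l,[u_{i'}^{l'},u_j^{\pm1}]]\big\|\le C\epsilon(i'-j)\big(\epsilon(i-j)+\epsilon(i-i')\big).$$
For each $i'$, the sum of the right side over $i$ and $j$ is bounded, by (8). It follows that $\|[G,[G,H]]\|\le C/L$.

Let $P$ be a real polynomial. The map $[P(G),\cdot\,]$ is the product of $[G,\cdot\,]$ and a fixed polynomial in left and right multiplication by $G$. These maps commute, and $\|G\|\le3$. Therefore
$$\big\|[P(G),[P(G),H]]\big\|\le C_P/L.$$

Apply (9) to the vector $\phi=P(G)\psi^0$. Since $H\psi^0=E\psi^0$,
$$\langle(G-\delta)\phi,\phi\rangle\le\langle(E-H)\phi,\phi\rangle=\tfrac12\big\langle[P(G),[P(G),H]]\psi^0,\psi^0\big\rangle\le C_P/L.$$
Letting $N\to\infty$ gives
$$\int P(a_L)^2(a_L-\delta)\,d\nu\le C_P/L.$$

By Birkhoff's theorem, $a_L$ converges boundedly $\nu$-almost everywhere to a function $a_\infty$. Thus $\int P(a_\infty)^2(a_\infty-\delta)\,d\nu\le0$ for every real polynomial $P$, and hence for every real continuous $P$. So $a_\infty\le\delta$ holds $\nu$-almost everywhere.

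On the other hand, ergodicity gives $a_L\to\frac12\sin\gamma>\delta$ Lebesgue-almost everywhere. Therefore $\nu$ is singular.

### 4.4. Passing to eigenvectors of $U$

Let $U^{2r}\psi^0=\zeta\psi^0$. Then $\psi^0$ is the orthogonal sum of the $2r$ vectors
$$\frac1{2r}\sum_{i=0}^{2r-1}z^{-i}U^i\psi^0,\qquad z^{2r}=\zeta,$$
each of which lies in an eigenspace of $U$. One of them has squared norm at least $1/(2r)$. Let $\psi$ be its normalization. By Cauchy–Schwarz, every trigonometric polynomial $b$ satisfies
$$\|\mathrm{Op}(b)\psi\|^2\le\sum_{i=0}^{2r-1}\|\mathrm{Op}(b\circ A^i)\psi^0\|^2.$$
Any limit measure $\mu$ of the vectors $\psi$ therefore satisfies $\mu\le\sum_{i=0}^{2r-1}A^i_*\nu$. It is a singular semiclassical measure. ∎

## 5. Proofs of Theorem 3 and Corollary 4

In the proof of Theorem 3, constants may depend on $A$, $m$ and $\beta$. We may assume that $\beta\le1$ and that $N$ is large.

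Put $w=w_{-m,m}$, $\theta(t)=\omega(m,A^tm)/N$ and $f=w\,e(\theta)$. By Lemma 5, $\|f\|_B\le1$. The function
$$c_{-m,m}(t)=\langle W^tT(m)\psi,T(m)\psi\rangle$$
is the Fourier transform of a positive measure with an atom of mass at least $\beta^2$. By Wiener's lemma, the mean value of $w$ is at least $b:=\beta^4$.

Set
$$R=\lceil(2g+1)\log_2N\rceil,\qquad k=R^5,\qquad L=\lceil C_1\sqrt{\log k}\,\rceil,\qquad\eta=e^{-C_0L}.$$
The constants $C_0=C_0(A)\ge2$ and $C_1=C_1(A,\beta)$ are chosen in Step 3.

**Step 1: $f$ is almost constant on long progressions.** Write $f(t)=\mathbb E[\xi\, e(t\alpha)]$ for a random pair $(\xi,\alpha)$ with $|\xi|\le1$. Take $d=\lceil16\eta^{-2}\log k\rceil$ independent samples, and put
$$f_1(t)=\frac1d\sum_{i=1}^d\xi_i\,e(t\alpha_i).$$
Call $t$ *bad* if $|f(t)-f_1(t)|>\eta$. By Hoeffding's inequality, each $t$ is bad with probability at most $4e^{-d\eta^2/4}\le k^{-3}$.

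Let $q_0=\lceil4\pi k/\eta\rceil^d$. Choose an integer $M\ge2kq_0+L$ so large that the average of $\frac1L\sum_{a=0}^{L-1}w(t+a)$ over $0\le t<M$ is at least $3b/4$. Fix a sample with at most $2Mk^{-3}$ bad points in $[0,2M)$.

By Dirichlet's theorem there is an integer $q$ such that every $q\alpha_i$ is within $\eta/(4\pi k)$ of $\mathbb Z$, and
$$1\le q\le q_0\le\exp\exp\big(C\sqrt{\log\log N}\big).\tag{10}$$
Then $|f_1(t+qj)-f_1(t)|\le\eta$ for all $t$ and all $0\le j\le2k$.

At least $bM/4$ values $t_0\in[0,M)$ satisfy $\frac1L\sum_{a=0}^{L-1}w(t_0+a)\ge b/2$. At most $2ML(2k+1)k^{-3}=o(M)$ values have a bad point among the $t_0+a+qj$ with $0\le a<L$ and $0\le j\le2k$. Choose $t_0$ in the first set and outside the second. Then
$$\mathcal A=\{0\le a<L:\ w(t_0+a)\ge b/4\}$$
has at least $bL/4$ elements, and
$$|f(t_0+a+qj)-f(t_0+a)|\le3\eta\qquad(a\in\mathcal A,\ 0\le j\le2k).$$

**Step 2: taking logarithms.** For a function on $\{0,\dots,2k\}$, let $\|\cdot\|_*$ be the infimum of the $B$-norms of its extensions to $\mathbb Z$. This norm is submultiplicative and lies between the supremum norm and the $\ell^1$ norm. For $a\in\mathcal A$ and $0\le j\le2k$, put
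$$y_a(j)=\frac{f(t_0+a+qj)}{f(t_0+a)}-1,\qquad h_a=\frac1{2\pi}\operatorname{Im}\log(1+y_a).$$
Then $\|y_a\|_*\le5/b$, and both $|y_a|$ and $|h_a|$ are at most $12\eta/b\le e^{-L}$. Since $f=w\,e(\theta)$ with $w\geq0$,
$$h_a(j)\equiv\frac{\omega(m,A^aV_jm)}N\pmod1,\qquad V_j=A^{t_0}(A^{qj}-I).\tag{11}$$

Truncate the Taylor series of the logarithm at degree $J=\lceil(\log k)/L\rceil$. The remainder has $\ell^1$ norm at most $2(2k+1)e^{-L(J+1)}\le1$. The retained terms have $*$-norm at most $2(5/b)^J$. Hence
$$\|h_a\|_*\le(5/b)^{J}\le(5/b)^{1+L/C_1^2}.\tag{12}$$

**Step 3: an integer combination of small norm.** The group $\mathbb Z[A]$ has rank $2g$. By Cramer's rule, any $2g+1$ of the matrices $A^a$, $a\in\mathcal A$, satisfy a nontrivial integer relation with coefficients at most $e^{C'L}$, where $C'=C'(A)$. Take $C_0=C'+2$.

By (11), the same combination of the $h_a$ is integer-valued. Its modulus is at most $(2g+1)e^{C'L}\cdot12\eta/b<1$, so it vanishes. Thus the $h_a$ span a real vector space of dimension at most $2g$.

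Fix $s$ with $\Lambda^s\ge2$. Choose $\mathcal A'\subset\mathcal A$ within one residue class modulo $s$, with $|\mathcal A'|\ge bL/(4s)$. The subset sums of the matrices $A^a$, $a\in\mathcal A'$, are distinct: at an eigenvalue of modulus $\Lambda$, the top term of any difference dominates the others.

By (12), the corresponding subset sums of the $h_a$ lie in a ball of radius $L(5/b)^{1+L/C_1^2}$. By volume comparison in dimension at most $2g$, two different subsets give sums within distance
$$CL\,(5/b)^{1+L/C_1^2}\,2^{-bL/(8gs)}.$$
Fix $C_1$ so large that this tends to zero as $L\to\infty$.

Taking the difference, we obtain a nonzero $X\in\mathbb Z[A]$ with $|X|\le e^{CL}$, and a real function $h$ with $\|h\|_*\le\frac12$, such that $H=Nh$ is integer-valued and
$$H(j)\equiv u(j):=\omega(m,XV_jm)\pmod N,\qquad0\le j\le2k.\tag{13}$$
Note that $|H|\le N$. Also $\det X\ne0$, because $K$ is a field.

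**Step 4: $H$ satisfies a short recurrence.** Consider an $r\times r$ submatrix of $(h(i+j))_{0\le i,j\le k}$. The $r\times r$ matrices $(e(i\alpha)e(j\alpha))$ have trace norm $r$, so this submatrix has trace norm at most $r/2$. The arithmetic–geometric mean inequality, applied to its singular values, bounds its determinant by $2^{-r}$ in modulus.

The integer matrix $(u(i+j))$ has rank at most $2g+1$, and $h-u/N$ is integer-valued. Expanding the determinant linearly in each column shows that it lies in $N^{-(2g+1)}\mathbb Z$. It therefore vanishes when $r=R+1$.

So the rows $0,\dots,R$ of $(H(i+j))$ are linearly dependent. Let $S$ denote the shift, $SH(j)=H(j+1)$. By Cramer's rule there is a nonzero $Q\in\mathbb Z[z]$, of degree at most $R$ and with coefficients at most $R!\,N^R$ in modulus, such that $Q(S)H=0$ on $[0,k]$.

**Step 5: only cyclotomic factors are needed.** Factor $Q=cz^\nu Q_0Q_1$. Here $Q_0$ is a product of cyclotomic polynomials, and $Q_1$ is monic with no root equal to zero or to a root of unity. Then $(Q_0Q_1)(S)H=0$ on $[R,k]$. We remove the roots of $Q_1$ one at a time.

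Suppose that $\zeta$ is a root of $Q_1$, that $(z-\zeta)P(z)$ is a monic divisor of $Q$ over $\overline{\mathbb Q}$, and that $(S-\zeta)P(S)H=0$ on $[R,k]$. Then $y=P(S)H$ satisfies $y(j)=\zeta^{j-R}y(R)$ on $[R,k]$.

The heights of the roots of $Q$, counted with multiplicity, sum to at most the logarithm of its Mahler measure, which is $O(R^2)$. Estimating at each place gives
$$\mathrm{ht}\,y(j)\le\log(2^RN)+\sum_{Q(\xi)=0}\mathrm{ht}\,\xi\ll R^2.$$
If $y(R)\ne0$, then $(k-R)\,\mathrm{ht}\,\zeta\ll R^2$, so $\mathrm{ht}\,\zeta\ll R^{-3}$. For large $N$ this contradicts (D). Hence $y=0$ on $[R,k]$. Repeating the argument, we conclude that
$$Q_0(S)H=0\quad\text{on }[R,k].\tag{14}$$

**Step 6: reduction modulo $p$.** Let $p\mid N$, and put
$$Y=XA^{t_0+qR}(A^q-I)Q_0(A^q).$$
Applying $S-1$ to (14) and using (13) gives
$$\omega(m,YA^{qj}m)\equiv0\pmod p,\qquad0\le j<2g.\tag{15}$$

Let $\Gamma=\det(\omega(m,A^{i+j}m))_{0\le i,j<2g}$, which is nonzero by (2). If $p\mid\Gamma\det X$, then $\varpi(p)\le|\mathrm{GL}(2g,\mathbb F_p)|\le e^{CL}$. If $p\mid\Delta_q$, then $\varpi(p)\le q$. In both cases we are done.

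Otherwise $A^q$ has distinct eigenvalues modulo $p$, so the matrices $A^{qj}$, $0\le j<2g$, form a basis of $\mathbb Z[A]/p\mathbb Z[A]$. Since $p\nmid\Gamma$, (15) gives $Y\equiv0\pmod p$. Since $p\nmid\det X$, it follows that
$$(A^q-I)Q_0(A^q)\equiv0\pmod p.$$

Thus an eigenvalue of $A^q$ in $\overline{\mathbb F}_p$ is a root of a cyclotomic polynomial $\Phi_l$ with $\varphi(l)\le R$, and hence with $l\le2R^2$. So $1$ is an eigenvalue of $A^{ql}$ modulo $p$. The characteristic polynomial of $A^{ql}$ has the form $z^gP(z+z^{-1})$ with $P\in\mathbb Z[z]$, so this eigenvalue is repeated. Therefore $\varpi(p)\le2qR^2$. By (10), this proves Theorem 3. ∎

**Proof of Corollary 4.** By Theorem 3, for each $m\ne0$ we have $\langle T(m)\psi,\psi\rangle\to0$ along $\mathcal N$, uniformly over unit eigenvectors. This is the equidistribution statement.

Put $y=\exp\exp((\log\log x)^{2/3})$. Since $0<|\Delta_n|\le e^{Cn}$, only $O(y^2)$ primes satisfy $\varpi(p)\le y$. This gives the count of exceptional primes.

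Every exceptional $N\in[3,x]$ is a product of such primes. Replacing these primes by the smallest ones shows that, for large $x$, the number of such $N$ is at most the number of integers up to $x$ with no prime factor above $y^3$. That number is $O(x\exp(-\log x/(6\log y)))$ by [Te, Theorem III.5.1]. ∎
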